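\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\v{\varepsilon}
\def\R{\mathbb R}
\def\M{\mathbb M}
\def\D{\mathbb D}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Q{{\bf Q}}
\def\Ent{{\rm Ent}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Large Deviations for the Zero-Range Process]{Large Deviations for the Zero-Range Process on the Half-Line: Bounded Rates and Condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the full dynamical Large Deviation Principle for the symmetric zero-range process on the half-line when the jump rate has a finite positive limit. Occupation numbers then have exponential moments only near zero, and one site can carry macroscopic mass. Profiles are compared in the weighted Borovkov metric. The rate function is the usual quadratic one, with the constraint that the fugacity is maximal on the singular part of the profile. The rates need not be monotone, so condensing processes are included, and we obtain their hydrodynamic limit above the critical density in every dimension. In dimensions $d\ge2$ the quadratic formula is shown to be false, even for smooth subcritical profiles.
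\end{abstract}

\maketitle

\section{\bf Introduction}

Large deviations from the hydrodynamic limit are well understood for particle systems with bounded or light-tailed occupation numbers, see \cite{KOV}, \cite{KL}. For the zero-range process they were studied by Benois, Kipnis and Landim \cite{BKL}, and matching upper and lower bounds are given in \cite{FG}, \cite{FGH}. In these works the equilibrium occupation number has all exponential moments, which forces the jump rate to be unbounded. If the rate is bounded, it costs only $e^{-cN}$ to put $N$ particles on one site, and the usual super-exponential replacement lemma is not available. This obstacle is common to models with exponential tails, see the discussion in \cite{CF}.

For bounded rates even the law of large numbers is incomplete. Decreasing rates can produce condensation above a critical density \cite{Ev}, \cite{GSS}. Stamatakis \cite{St} proved the hydrodynamic limit for subcritical profiles. For general profiles Loulakis and Stamatakis \cite{LS} obtained an equation for generalized Young measures, but not a closed equation for the density. To our knowledge, the closed equation and the Large Deviation Principle (LDP) have both remained open. They are the subject of this paper.

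Let $\eta_x$ be the number of particles at site $x\in\{1,2,\dots\}$. A particle jumps from $x$ to each neighbouring site of this set at rate $N^2g(\eta_x)$. Our only assumption is the following.

\medskip
$[{\bf G}]$. {\it $g(0)=0$, $g(k)>0$ for $k\ge1$, and $g(k)\to1$ as $k\to\infty$.}
\medskip

Put $g^*:=\sup g$ and
$$
\nu_\varphi(k):=\frac1{Z(\varphi)}\frac{\varphi^k}{g(1)\cdots g(k)},\qquad R(\varphi):=\sum_k k\nu_\varphi(k).
$$
The normalizing series $Z$ has radius of convergence $1$. The {\it critical density} is $\rho_c:=R(1-)\le\infty$. It is finite, for example, for $g(k)=1+b/k$ with $b>2$. The {\it fugacity} $\Phi$ is the inverse of $R$ on $[0,\rho_c)$, and $\Phi:=1$ on $[\rho_c,\infty)$. From $g(k+1)\nu_\varphi(k+1)=\varphi\nu_\varphi(k)$ we get
\begin{equation}\label{1.1}
\sum_k g(k)\nu_\varphi(k)=\varphi,\qquad \sum_k g(k)(k-1)\nu_\varphi(k)=\varphi R(\varphi).
\end{equation}
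Thus ${\rm Cov}(k,g(k))=\varphi$, and the Cauchy--Schwarz inequality gives $R'(\varphi)={\rm Var}(k)/\varphi\ge1/g^*$. So $\Phi$ is Lipschitz with constant $g^*$.

Fix $T>0$ and $\varphi_0\in(0,1)$, and let $\gamma:=R(\varphi_0)$. The product measure $\nu$ with marginals $\nu_{\varphi_0}$ is reversible. Denote by $\P_N$ the law on $[0,T]$ of the process started from $\nu$. We establish the LDP for
$$
\pi^N_t:=\frac1N\sum_{x\ge1}\eta_x(t)\delta_{x/N},\qquad 0\le t\le T.
$$

At a fixed time, $x\mapsto\pi^N_t[0,x]$ is a rescaled random walk whose steps have exponential moments only near zero. Klebaner and Mogulskii \cite{KM} treat such walks on the half-line. They keep the singular part of the path and charge it linearly, they measure the distance between completed graphs, and they use the weight $1/(1+x)$ to control infinity. We take their space as the state space of the dynamics, and find how the singular part can evolve.

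Two further steps are needed. Lemma 6.2 is a replacement estimate that remains valid in the presence of condensates. Lemma 3.1 approximates a path by regular ones, using a nonlinear resolvent that commutes with shifts of the graph. We also use several known tools: the entropy formulation of the LDP \cite{Ma}, the joint study of density and jump rate \cite{LS}, monotone operators \cite{Br}, and the $H^{-1}$ method \cite{CY}.

Section 2 describes the state space, and Section 3 states the results. The proofs are in Sections 4--9. The resolvent is constructed in the Appendix.

\section{\bf The space $(\M,r)$.}

For a Radon measure $\pi\ge0$ on $\R_+=[0,\infty)$ write $S(x):=\pi[0,x]$, and let $\pi=\rho\,dx+\pi^s$ be its Lebesgue decomposition. Put
$$
u:=\Phi(\rho),\qquad p:=\sqrt u .
$$
Indices, primes and accents on $\pi$ carry over to $S,\rho,u,p$.

Let $\M$ be the set of $\pi$ with $S(x)/x\to\gamma$ as $x\to\infty$. For $\pi\in\M$ put
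$$
\hat S(x):=\frac{S(x)-\gamma x}{1+x}\quad(x\ge0),\qquad \hat S(x):=0\quad(x<0),
$$
and let $\Gamma_\pi$ be the graph of $\hat S$, completed by vertical segments at the jumps. Define $r(\pi,\pi')$ as the Hausdorff distance between $\Gamma_\pi$ and $\Gamma_{\pi'}$ in the maximum norm of $\R^2$. This is the weighted Borovkov metric of \cite{KM}.

For monotone functions, local convergence of completed graphs is the same as convergence at continuity points. So $r(\pi_n,\pi)\to0$ if and only if $\pi_n\to\pi$ vaguely and $\sup_n\sup_{x\ge U}|\hat S_n(x)|\to0$ as $U\to\infty$. It follows that $\M$ is Polish, and that for any sequence $(U_i)$ the set
\begin{equation}\label{2.1}
\{\pi:\ |\hat S(x)|\le1/i\ \mbox{ for all } x\ge U_i,\ i\ge1\}
\end{equation}
is compact. We write $\D:=D([0,T];\M)$, with the Skorohod topology.

The Laplace transform $\psi(\lambda):=Z(\varphi_0e^\lambda)/Z(\varphi_0)$ is finite for $\lambda<\lambda_+:=-\log\varphi_0$ and infinite for $\lambda>\lambda_+$. Let $\Lambda$ be the Legendre transform of $\log\psi$, and
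$$
J(\pi):=\int_0^\infty\Lambda(\rho)\,dx+\lambda_+\pi^s(\R_+).
$$
We need two known facts. The first is the duality formula \cite{Ro}
\begin{equation}\label{2.2}
J(\pi)=\sup\Big\{\la\pi,\lambda\ra-\int\log\psi(\lambda(x))\,dx:\ \lambda\in C_c(\R_+),\ \max\lambda<\lambda_+\Big\}.
\end{equation}
The second is the lower bound of \cite[Theorem 3.1]{KM}: for $\pi\in\M$ and $\v>0$,
\begin{equation}\label{2.3}
\liminf_{N\to\infty}\frac1N\log\P_N\big(r(\pi^N_0,\pi)<\v\big)\ge-J(\pi).
\end{equation}
In \cite{KM} the walk is interpolated linearly. This moves the graph of $S$ horizontally by at most $1/N$, and does not affect (\ref{2.3}).

\section{\bf Statements of main results. The rate function $I$.}

Call $\pi\in\M$ {\it saturated} if $u$ has a continuous version on $\R_+$ and
\begin{equation}\label{3.1}
u=1\qquad\pi^s\mbox{-almost everywhere.}
\end{equation}
A path $\pi\in\D$ is {\it admissible} if it is continuous, $\partial_xp\in L^2([0,T]\times\R_+)$, and $\pi_t$ is saturated for almost every $t$.

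A {\it test function} is an $H\in C_c^\infty([0,T]\times\R_+)$ with $\partial_xH(t,0)=0$. Double integrals are over $[0,T]\times\R_+$. Put
$$
\ell(\pi,H):=\la\pi_T,H_T\ra-\la\pi_0,H_0\ra-\int_0^T\la\pi_t,\partial_tH_t\ra\,dt-\iint u\,\partial_x^2H,
$$
$$
K(\pi):=\sup_H\Big\{\ell(\pi,H)-\iint u\,(\partial_xH)^2\Big\}.
$$
The rate function is
$$
I(\pi):=\begin{cases}J(\pi_0)+K(\pi),&\mbox{if $\pi$ is admissible};\\ \infty,&\mbox{otherwise.}\end{cases}
$$
The next lemma collects the properties that we need. We use the convention $0/0=0$.

\bigskip
{\bf Lemma 3.1.} {\it

$I.$ Let $\pi,\pi'\in\M$ be saturated, with $\partial_xp$, $\partial_xp'$ and $W:=S-S'$ in $L^2(\R_+)$. Then
\begin{equation}\label{3.2}
-\int W\,\partial_x(u-u')\ge\frac{\|u-u'\|_2^2}{g^*},\qquad
-\int W\,\partial_x(p-p')\ge\frac{\|p-p'\|_3^3}{g^*}.
\end{equation}

$II.$ An admissible path has $K(\pi)<\infty$ if and only if there is a field $E$ with $\iint uE^2<\infty$ and
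\begin{equation}\label{3.3}
\ell(\pi,H)=2\iint uE\,\partial_xH\quad\mbox{for all test functions }H.
\end{equation}
With $j:=2uE-\partial_xu$, equation (\ref{3.3}) is equivalent to $S_t-S_0=-\int_0^tj_s\,ds$ in $L^2(\R_+)$ for all $t$. In this case
\begin{equation}\label{3.4}
K(\pi)=\iint uE^2=\iint\Big(\frac j{2p}+\partial_xp\Big)^2.
\end{equation}

$III.$ Call $\pi$ regular if $I(\pi)<\infty$ and $E$ can be chosen with $\int_0^T(\|E_t\|_2^2+\|E_t\|^2_\infty)dt<\infty$. Whenever $I(\pi)<\infty$, there are regular paths $\pi^n$ such that
$$
\iint(S^n-S)^2\to0,\qquad\limsup_{n\to\infty} I(\pi^n)\le I(\pi).
$$}

Lemma 3.1 is proved in Section 5. Here is the main result.

\bigskip
{\bf Theorem 3.1.} {\it Assume $[{\bf G}]$. The level sets of $I$ are compact in $\D$. For every closed $F\subset\D$ and open $O\subset\D$,
$$
\limsup_{N\to\infty}\frac1N\log\P_N(\pi^N\in F)\le-\inf_FI,\qquad
\liminf_{N\to\infty}\frac1N\log\P_N(\pi^N\in O)\ge-\inf_OI.
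$$}

We compare this with earlier results. The functional $K$ is the one in \cite{BKL}, \cite{FG}, \cite{FGH}. There, paths of finite cost are absolutely continuous in space and $\Phi$ is strictly increasing. Here singular measures have finite cost, and $\Phi$ may be constant on a half-line. The static term $J$ is the rate function of \cite{KM}.

The constraint (\ref{3.1}) is essential. For example, the constant path $\gamma\,dx+\delta_1$ has $J=\lambda_+$ and $K=0$, but $I=\infty$. An atom acts on its surroundings as a reservoir of fugacity $1$. A similar boundary condition, at prescribed slow sites of attractive systems, occurs in \cite{SX}.

The proof also yields the law of large numbers.

\bigskip
{\bf Corollary 3.1.} {\it Start the process from laws $\mu_N$ with relative entropy $\Ent(\mu_N|\nu)=O(N)$, and suppose that $\pi^N_0\to\pi_0\in\M$ vaguely in probability. Then $\pi^N$ converges in probability in $\D$ to the unique admissible path that starts at $\pi_0$ and satisfies $\ell(\pi,\cdot)=0$, that is, $\partial_t\pi=\partial_x^2\Phi(\rho)$ with no flux at $0$.}
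\bigskip

The entropy condition allows any configuration of $O(N)$ particles on the first $O(N)$ sites, with equilibrium beyond. So supercritical profiles and atoms are covered.

Finally, consider the same process on the torus $(\mathbb Z/N\mathbb Z)^d$, with $\pi^N_t:=N^{-d}\sum_x\eta_x(t)\delta_{x/N}$ and the weak topology on measures. The law of large numbers extends to all dimensions, but the formula $J+K$ does not.

\bigskip
{\bf Theorem 3.2.} {\it Assume $[{\bf G}]$.

$I.$ Let $d\ge1$. Suppose that $\sup_N\E N^{-d}\sum_x\eta_x(0)^2<\infty$ and $\pi_0^N\to\rho_0\,dx$ in probability, with $\rho_0$ bounded. Then $\pi^N_t\to\rho_t\,dx$ in probability for every $t$, where $\rho$ is the bounded weak solution of $\partial_t\rho=\Delta\Phi(\rho)$ starting at $\rho_0$.

$II.$ Let $d\ge2$, and start the process from $\nu$. Let $\rho$ be smooth and non-constant, with $\gamma\le\rho<\rho_c$. Then for every $T$ and every neighbourhood $O$ of the constant path $\rho\,dx$,
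$$
\liminf_{N\to\infty}N^{-d}\log\P_N(\pi^N\in O)\ge-\lambda_+\int(\rho-\gamma)\,dx.
$$}

Part $I$ removes the restriction $\rho_0<\rho_c$ of \cite{St}. For the path in part $II$, the formula $J+K$ gives
$$
\int\Lambda(\rho)\,dx+T\int|\nabla\sqrt{\Phi(\rho)}|^2dx,
$$
which tends to infinity with $T$. So the upper bound with this formula is false for large $T$. We do not identify the true rate function for $d\ge2$. Other anomalies in $d\ge2$, for the Kipnis--Marchioro--Presutti model, were found by Heydecker \cite{He}.

\section{\bf Proof of Theorem 3.1.}

Put $u^N(t,x):=g(\eta_{\lceil Nx\rceil}(t))$. Bounded sets of $L^\infty$ carry the weak-$*$ topology. The theorem follows from two lemmas, proved in Sections 7 and 8.

\bigskip
{\bf Lemma 4.1.} {\it Let $\Q_N$ be laws of particle trajectories such that $\Ent(\Q_N|\P_N)\le(c+o(1))N$ along a subsequence. Along it, $(\pi^N,u^N)$ is tight under $\Q_N$. Every limit has the form $(\pi,\Phi(\rho))$, and $\E I(\pi)\le c$.}

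\bigskip
{\bf Lemma 4.2.} {\it If $I(\pi)<\infty$, there are laws $\Q_N$ with $\Ent(\Q_N|\P_N)\le(I(\pi)+o(1))N$ under which $\pi^N\to\pi$ in probability.}

\begin{proof}[Proof of Theorem 3.1]
$(i)$ Upper bound. Suppose that $-N^{-1}\log\P_N(\pi^N\in F)\to c<\infty$ along a subsequence. The laws $\Q_N:=\P_N(\,\cdot\,|\pi^N\in F)$ have entropy $(c+o(1))N$. By Lemma 4.1, $\pi^N$ has a limit in law that lies in $F$ and satisfies $\E I(\pi)\le c$. Hence $\inf_FI\le c$.

$(ii)$ Lower bound. For every event $A$,
\begin{equation}\label{4.1}
\Q_N(A)\log\frac1{\P_N(A)}\le\Ent(\Q_N|\P_N)+\log2.
\end{equation}
Given $\pi\in O$ with $I(\pi)<\infty$, apply this to $A=\{\pi^N\in O\}$ and the laws of Lemma 4.2.

$(iii)$ Level sets. Let $I(\pi^n)\le c$. By Lemma 4.2 there are $N_n\uparrow\infty$ and laws of entropy at most $(c+1/n)N_n$ under which the distance between $\pi^{N_n}$ and $\pi^n$ tends to $0$ in probability. By Lemma 4.1 a subsequence of the Dirac masses at $\pi^n$ converges. Its limit is a Dirac mass at some $\pi$, and $I(\pi)\le c$.
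\end{proof}

\section{\bf Proof of properties of the rate function, Lemma 3.1.}

\begin{proof}
$I$. Let $w$ be $u-u'$ or $p-p'$. Then
$$
\int_{[0,L]}w\,d(\pi-\pi')=w(L)W(L)-\int_0^LW\,\partial_xw .
$$
By (\ref{3.1}), $w\ge0$ on $\pi^s$ and $w\le0$ on $\pi'^s$. So the left side is at least
$$
\int_0^Lw(\rho-\rho')\ge\frac1{g^*}\int_0^L|w|\,|u-u'|.
$$
Let $L\to\infty$ along a sequence with $W(L)\to0$, and use $|u-u'|\ge|p-p'|^2$.

\medskip
$II$. The functions $\partial_xH$ include $C_c^\infty((0,T)\times(0,\infty))$, so they are dense in $L^2(u\,dt\,dx)$. The Riesz theorem gives (\ref{3.3}) and $K(\pi)=\iint uE^2$. The rest follows from $\la\pi_t,H_t\ra=-\int S_t\,\partial_xH_t$, $\int u\,\partial_x^2H=-\int\partial_xu\,\partial_xH$ and $\partial_xu=2p\,\partial_xp$. Note that $j$ and $j/p$ are square integrable.

\medskip
$III$. {\it Step 1: convolution.} Extend $S$ and $j$ to $\R$ as odd functions, so that $\pi=dS$ is even. Let $k_n$ be the centred Gaussian density with variance $1/n$, and put
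$$
\bar S:=k_n*S,\qquad\bar\rho:=k_n*\pi,\qquad\bar j:=k_n*j.
$$
Since $J(\pi_0)<\infty$ and $\Lambda(a)\ge c\min\{(a-\gamma)^2,|a-\gamma|\}$, the measure $\pi_0-\gamma\,dx$ is the sum of an $L^2$ function and a finite measure. Hence $\bar\rho_0-\gamma\in H^1(\R)$. Also, $\bar S_0-S_0$ is the convolution of this measure with a kernel that tends to $0$ in $L^1\cap L^2$.

By part $II$, the map $t\mapsto S_t-S_0$ is continuous in $L^2$. Therefore
$$
\delta_n:=\sup_t\|\bar S_t-S_t\|_2\to0,
$$
and $t\mapsto\bar\rho_t-\gamma$ is continuous in $H^1$. So $\bar\rho$ is continuous and tends to $\gamma$ at infinity, uniformly in $t$. As it is positive, $0<c_n\le\bar\rho\le C_n<\infty$. Finally, $J(\bar\pi_0)\le J(\pi_0)$, by Jensen's inequality and $\Lambda'\le\lambda_+$.

{\it Step 2: the resolvent.} Let $\v:=\sqrt{\delta_n}+1/n$. For each $t$, let $\tilde S_t$ be the solution of
\begin{equation}\label{5.1}
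\tilde S_t-\v\,\partial_x\tilde p_t=\bar S_t,\qquad\tilde p_t=\sqrt{\Phi(\partial_x\tilde S_t)},
\end{equation}
given by Lemma 10.1. It is odd by uniqueness. We take $\pi^n:=\tilde\pi=d\tilde S$. By that lemma, $\tilde\rho$ is bounded away from $0$, $\partial_x\tilde p$ is bounded, and $J(\tilde\pi_0)\le J(\pi_0)$.

Equation (\ref{5.1}) is invariant under vertical and horizontal shifts of the graph. Vertical shifts and (\ref{10.1}) give
$$
\int(|\tilde S_t-\tilde S_s|-b)_+\le\int(|\bar S_t-\bar S_s|-b)_+,\qquad b\ge0.
$$
So $\bar S\mapsto\tilde S$ is a contraction in both $L^2$ and $L^\infty$. Consequently $\tilde S_t-\tilde S_0=-\int_0^t\tilde j_s\,ds$, where for a.e. $t$
\begin{equation}\label{5.2}
\|\tilde j_t\|_2\le\|j_t\|_2,\qquad\|\tilde j_t\|_\infty\le\|k_n\|_2\|j_t\|_2.
\end{equation}

Next let $b>0$. Apply (\ref{10.1}) to the pairs $(\bar S_{t+h},\bar S_t(\cdot+bh))$ and $(\bar S_t(\cdot-bh),\bar S_{t+h})$, add, divide by $h$, and let $h\downarrow0$. On the left use Fatou's lemma. On the right the integrands are at most $|\bar S_{t+h}-\bar S_t|^2/(h^2bc_n)$, which converges in $L^1$ for a.e. $t$. With Jensen's inequality we get
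$$
\int(|\tilde j_t|-b\tilde\rho_t)_+\le\int(|\bar j_t|-b\bar\rho_t)_+\le\int(|j_t|-b\rho_t)_+ .
$$
Integration over $b\ge B$ and over $t$ yields
\begin{equation}\label{5.3}
\iint\frac{(|\tilde j|-B\tilde\rho)_+^2}{\tilde\rho}\le\iint\frac{(|j|-B\rho)^2_+}{\rho}=:\omega(B).
\end{equation}
Since $j^2/\rho\le g^*j^2/u$ is integrable, $\omega(B)\to0$ as $B\to\infty$.

{\it Step 3: convergence of $\partial_x\tilde p$ and $\tilde j$.} From now on, norms and scalar products are taken on $[0,T]\times\R_+$. Put $z:=\partial_xp$ and $\tilde z:=\partial_x\tilde p$. By (\ref{5.1}) and (\ref{5.2}), $\tilde z\in L^2$. Since $\tilde S-S=\v\tilde z+(\bar S-S)$, part $I$ gives
\begin{equation}\label{5.4}
\frac{\|\tilde p-p\|_3^3}{\v g^*}+\|\tilde z-z\|_2^2\le-\la\tilde z-z,z\ra+\frac{\sqrt T\delta_n}{\v}\|\tilde z-z\|_2 .
\end{equation}
Hence $\tilde z$ is bounded in $L^2$, $\tilde p-p\to0$ in $L^3$, and $\tilde S-S\to0$ in $L^2$. Then $\tilde z\to z$ weakly, and by (\ref{5.4}) also strongly. Likewise $\tilde j\to j$ weakly, and by (\ref{5.2}) strongly.

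The path $\tilde\pi$ is admissible. It is regular, because $\tilde E=(\tilde j+\partial_x\tilde u)/(2\tilde u)$ and $\inf\tilde u>0$.

{\it Step 4: low densities.} The function $u^\circ:=\Phi(k_1*\pi_0)$ has a positive infimum $4\delta_0\le\varphi_0$. Part $I$, applied to $\tilde\pi_t$ and $(k_1*\pi_0)dx$, bounds $\|\tilde p-\sqrt{u^\circ}\|_3$ uniformly in $n$. So the set $\{\tilde u<\delta_0\}$ has bounded measure. On this set $\tilde\rho\le C\tilde u$. Using (\ref{5.3}), we get for $\delta\le\delta_0$
$$
\iint\frac{\tilde j^2}{\tilde u}\le\iint\frac{\tilde j^2}{\max\{\tilde u,\delta\}}+C\big(\omega(B)+B^2\delta\big).
$$
Let $n\to\infty$, then $\delta\to0$, then $B\to\infty$. This gives $\limsup\|\tilde j/\tilde p\|_2\le\|j/p\|_2$. By Step 3, every weak limit of $\tilde j/\tilde p$ equals $j/p$ on $\{p>0\}$. Hence $\tilde j/\tilde p\to j/p$ strongly in $L^2$, and $K(\tilde\pi)\to K(\pi)$ by (\ref{3.4}).
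\end{proof}

\section{\bf Auxiliary statements.}

Let $\ell^N(H)$ denote $\ell(\pi^N,H)$ with $u^N$ in place of $u$. Since $g$ is bounded and $\partial_xH(t,0)=0$, Taylor's formula shows that the exponential martingale of $N\la\pi^N_t,H_t\ra$ has terminal value
\begin{equation}\label{6.1}
\exp\Big\{N\Big(\ell^N(H)-\iint u^N(\partial_xH)^2\Big)+O(1)\Big\},
\end{equation}
where $O(1)$ is uniform over trajectories.

\bigskip
{\bf Lemma 6.1.} {\it If $\Ent(\Q_N|\P_N)=O(N)$, then $\pi^N$ is tight in $\D$ under $\Q_N$, and its limits are continuous.}

\begin{proof}
The estimate at infinity is a time-uniform version of \cite[Lemma 6.1]{KM}. The sum $X_k:=\sum_{x\le k}(\eta_x-\gamma)$ changes by $\pm1$ at rate at most $2g^*N^2$. By stationarity and Chernoff's bound,
$$
\P_N\Big(\sup_{t\le T}|X_k(t)|>\v k\Big)\le(1+2g^*N^2T)\,\nu(|X_k|>\v k-1)\le CN^2e^{-ck},
$$
where $c=c(\v)>0$. Sum over $k\ge UN$. It follows that for any $\v$ and $M$ there is $U$ such that
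$$
\P_N\Big(\sup_{t\le T}\sup_{x\ge U}|\hat S^N_t(x)|>2\v\Big)\le e^{-MN}\quad\mbox{for all }N.
$$
By (\ref{4.1}), the path stays in a set of the form (\ref{2.1}) with $\Q_N$-probability as close to $1$ as we wish.

Now let $H$ be a time-independent test function and $a\in\R$. For large $N$, the process $\exp\{aN\la\pi^N_t,H\ra-C_H(|a|+a^2)Nt\}$ is a supermartingale. Doob's inequality on intervals of length $\delta$, with $|a|$ large, gives
$$
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\P_N\Big(\sup_{|t-s|\le\delta}|\la\pi_t^N-\pi^N_s,H\ra|>\v\Big)=-\infty.
$$
We conclude by (\ref{4.1}) and Jakubowski's tightness criterion.
\end{proof}

For the replacement estimate, fix $L,M\ge1$ and $\theta\in C_c[0,L)$. Let $F$ be the indicator of one integer $k\ge0$, or the identity. For $\v\in(0,1)$ and $n:=\lfloor\v N\rfloor$ put
$$
A(\eta):=\frac1N\sum_x\theta\Big(\frac xN\Big)\Big[g(\eta_x)F(\eta_x-1)-F(\eta_x)\,\frac1n\sum_{y=x+1}^{x+n}g(\eta_y)\Big].
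$$
Let $m(\eta):=N^{-1}\sum_{x\le LN}\eta_x$ and $\chi(m):=\min\{1,(M+1-m)_+\}$.

\bigskip
{\bf Lemma 6.2.} {\it If $\Ent(\Q_N|\P_N)=O(N)$, then, with $C$ independent of $\v$,
$$
\limsup_{N\to\infty}\E_{\Q_N}\int_0^T\big(A^2\chi(m)\big)(\eta(t))\,dt\le C\sqrt\v .
$$}

\begin{proof}
Let $h\in L^2(\nu)$ have norm $1$. Write $e_x$ for one particle at $x$, and put $a_x(\eta):=\sqrt{\varphi_0}\,h(\eta+e_x)$. For bounded $G$,
\begin{equation}\label{6.2}
\E_\nu[h^2g(\eta_x)G(\eta-e_x)]=\E_\nu[a_x^2G].
\end{equation}
In particular $\E_\nu a_x^2\le g^*$. By the same change of variables, the Dirichlet form of the process is $N^2\mathcal D(h)$, where $\mathcal D(h):=\sum_x\E_\nu(a_{x+1}-a_x)^2$.

For fixed $\eta$ let $q^2:=N\sum_x(a_{x+1}-a_x)^2$ and $\bar a^2:=N^{-1}\sum_{x\le N}a_x^2$. Then
$$
|a_x-a_y|\le q\sqrt{|x-y|/N},\qquad \max_{x\le(L+1)N}|a_x|\le\bar a+q\sqrt{L+1}.
$$
Here we use that the dimension is one. It follows that
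\begin{equation}\label{6.3}
\E_\nu\max_{x\le LN,\ x<y\le x+n}|a_x^2-a_y^2|\le C\sqrt\v\,(1+N\mathcal D(h)).
\end{equation}

Take $G:=A\chi(m)$. Since $|A|\le C(1+m)$, this function is bounded uniformly in $N$ and $\v$. For fixed $\v$, removing one particle changes $G$ by $o(1)$, uniformly in $\eta$. Indeed, only $m\le M+2$ matters. The averages over $y$ change by at most $g^*/n$, and by $[{\bf G}]$
$$
\max_{1\le k\le(M+2)N}\frac kN\,|g(k)-g(k-1)|\to0 .
$$
Expand $A$ in $\E_\nu[h^2AG]$. At a total cost $o(1)$, replace $G(\eta)$ by $G(\eta-e_x)$ in the terms containing $g(\eta_x)$, and by $G(\eta-e_y)$ in those containing $g(\eta_y)$. Then (\ref{6.2}) gives
$$
\E_\nu[h^2A^2\chi(m)]=\frac1{Nn}\sum_x\sum_{y=x+1}^{x+n}\theta\Big(\frac xN\Big)\E_\nu\big[(a_x^2-a_y^2)F(\eta_x)G\big]+o(1).
$$
Where $G\ne0$ we have $N^{-1}\sum_{x\le LN}F(\eta_x)\le L+M+1$, however the mass is distributed. So (\ref{6.3}) yields, uniformly in $h$,
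$$
\E_\nu[h^2A^2\chi(m)]\le C_1\sqrt\v\,(1+N\mathcal D(h))+o(1).
$$

For bounded local $V$, the Feynman--Kac formula (see \cite[Appendix 1]{KL}) gives
$$
\log\E_{\P_N}e^{\int_0^TV(\eta(t))dt}\le T\sup_h\{\E_\nu[h^2V]-N^2\mathcal D(h)\}.
$$
This holds on the half-line as well, since the rates are bounded and local functions form a core. For $V=NA^2\chi(m)/(C_1\sqrt\v)$ the right side is at most $TN(1+o(1))$. It remains to apply the entropy inequality
\begin{equation}\label{6.4}
\E_{\Q_N}Y\le\Ent(\Q_N|\P_N)+\log\E_{\P_N}e^Y
\end{equation}
to $Y=\int_0^TV(\eta(t))\,dt$.
\end{proof}

\section{\bf Proof of Lemma 4.1.}

\begin{proof}
Tightness follows from Lemma 6.1. Let $(\pi,u^\infty)$ be a limit of $(\pi^N,u^N)$.

{\it Step 1: local equilibrium.} Let $t$ be uniform on $[0,T]$ and independent of the trajectory. Put $v^N:=u^N(t,\cdot)$ and $f^N_k(x):={\bf 1}\{\eta_{\lceil Nx\rceil}(t)=k\}$. Along a further subsequence, $(\pi^N,u^N,t,v^N,(f_k^N))$ converges in law to $(\pi,u^\infty,t,v,(f_k))$. Since $\pi$ is continuous, $\pi_t^N$ converges jointly to $\pi_t$.

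Truncation in $k$ shows that $\sum_kkf_k\le\rho_t$ a.e. It also shows that for every function $b(k)=o(k)$,
$$
\frac1N\sum_x\theta\Big(\frac xN\Big)b(\eta_x(t))\longrightarrow\int\theta\sum_kb(k)f_k\,dx .
$$
In particular $\sum_kf_k=1$. The averages of $g(\eta_y)$ in $A$ converge locally uniformly to $v^\v(x):=\v^{-1}\int_x^{x+\v}v$. So $A(\eta(t))$ converges in law to
\begin{equation}\label{7.1}
\int\theta\,\big(g(k+1)f_{k+1}-v^\v f_k\big)dx
\end{equation}
when $F$ is the indicator of $k$, and to
\begin{equation}\label{7.2}
\int\theta\,(1-v^\v)\,d\pi_t+\int\theta\sum_k\big(g(k)(k-1)-k\big)f_k\,dx
\end{equation}
when $F$ is the identity. The variable $m(\eta(t))$ is tight and $M$ is arbitrary. Hence, by Lemma 6.2, both expressions tend to $0$ in probability as $\v\to0$.

Since $v^\v\to v$ a.e., (\ref{7.1}) gives $g(k+1)f_{k+1}=vf_k$. Together with $\sum f_k=1$, this implies $v\le1$, $f_k=\nu_v(k)$ and $R(v)\le\rho_t$. By (\ref{1.1}), expression (\ref{7.2}) is then
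$$
\int\theta\,(1-v)(\rho_t-R(v))\,dx+\int\theta\,(1-v^\v)\,d\pi^s_t+o(1).
$$
For $\theta\ge0$ both integrals are non-negative. Thus $\rho_t=R(v)$ where $v<1$, while $\rho_t\ge\rho_c$ where $v=1$. We have proved
\begin{equation}\label{7.3}
v=\Phi(\rho_t),\qquad\int\theta\,(1-v^\v)\,d\pi_t^s\to0\quad\mbox{in probability}.
\end{equation}

Let $\Xi$ be a bounded continuous function of $(\pi^N,u^N)$, and $H$ a test function. Then $\E[\Xi\iint u^NH]=T\,\E[\Xi\int v^NH_t]$. In the limit, $t$ is independent of $(\pi,u^\infty)$, so
$$
\E\Big[\Xi(\pi,u^\infty)\iint(u^\infty-\Phi(\rho))H\Big]=0.
$$
Hence $u^\infty=\Phi(\rho)=u$.

{\it Step 2: the cost.} For $\lambda$ as in (\ref{2.2}) and a test function $H$, let
$$
Y_{\lambda,H}:=\la\pi_0^N,\lambda\ra-\int\log\psi(\lambda)\,dx+\ell^N(H)-\iint u^N(\partial_xH)^2 .
$$
This is a continuous function of $(\pi^N,u^N)$, and $\E_{\P_N}e^{NY_{\lambda,H}}=e^{o(N)}$ by (\ref{6.1}). Apply (\ref{6.4}) to $N$ times the maximum of finitely many such functions, including $Y_{0,0}=0$. Let $N\to\infty$ using Fatou's lemma, and then exhaust a countable dense family of pairs $(\lambda,H)$. By (\ref{2.2}),
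$$
\E\,[J(\pi_0)+K(\pi)]\le c.
$$

{\it Step 3: admissibility.} The law $\P_N$ is invariant under time reversal. So Step 2 also gives $K(\pi^*)<\infty$ a.s., where $\pi^*_t:=\pi_{T-t}$. Testing $K(\pi)$ with $H_t$ and $K(\pi^*)$ with $H_{T-t}$, and adding, we get
$$
-2\iint u\,\partial_x^2H-2\iint u\,(\partial_xH)^2\le K(\pi)+K(\pi^*)\quad\mbox{for all }H.
$$
By the Riesz theorem, $\partial_xu$ is a function and $\iint(\partial_xu)^2/u<\infty$. That is, $\partial_xp\in L^2$. In particular $u_t$ is continuous for a.e. $t$, so $v^\v\to u_t$ at every point. Now (\ref{7.3}) gives (\ref{3.1}). Thus $\pi$ is admissible and $\E I(\pi)\le c$.
\end{proof}

\section{\bf Proof of Lemma 4.2 and Corollary 3.1.}

\begin{proof}[Proof of Lemma 4.2]
First let $\pi$ be regular, with field $E$. Let $\mu_N$ be $\nu$ conditioned on $r(\pi_0^N,\pi_0)<\v_N$. By (\ref{2.3}), if $\v_N\to0$ slowly enough, then $\Ent(\mu_N|\nu)\le(J(\pi_0)+o(1))N$.

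Choose $E_N\in C_c^\infty((0,T)\times(0,\infty))$ converging to $E$ in $L^2$, with supports in $\{x\le\log N\}$ and $C^1$ norms at most $\log N$. Let $\Q_N$ be the law of the process started from $\mu_N$, in which the jumps $x\to x\pm1$ have rates
$$
N^2g(\eta_x)\Big(1\pm\frac{E_N(t,x/N)}N\Big).
$$
Only finitely many rates are changed. Girsanov's formula gives
\begin{equation}\label{8.1}
\frac1N\Ent(\Q_N|\P_N)\le J(\pi_0)+\E_{\Q_N}\iint u^NE_N^2+o(1).
\end{equation}
The right side is bounded, so Lemma 4.1 applies. Every limit of $(\pi^N,u^N)$ has the form $(\pi',u')$, with $\pi'$ admissible and $\pi'_0=\pi_0$.

Under $\Q_N$, the Dynkin martingale of $\la\pi^N_t,H_t\ra$ has variance $O(1/N)$. Its terminal value is $\ell^N(H)-2\iint u^NE_N\partial_xH+o(1)$. Hence $\pi'$ satisfies (\ref{3.3}) with the same field $E$.

Put $W:=S'-S$ and $w:=u'-u$. By part $II$ of Lemma 3.1, $W_0=0$ and $\partial_tW=\partial_xw-2wE\in L^2$. By (\ref{3.2}),
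\begin{equation}\label{8.2}
\frac12\frac d{dt}\|W\|_2^2\le-\frac{\|w\|_2^2}{g^*}+2\|E_t\|_\infty\|w\|_2\|W\|_2\le g^*\|E_t\|^2_\infty\|W\|_2^2 .
\end{equation}
Gronwall's lemma gives $\pi'=\pi$. So $(\pi^N,u^N)\to(\pi,u)$ in probability, and the right side of (\ref{8.1}) tends to $J(\pi_0)+\iint uE^2=I(\pi)$.

For general $\pi$, apply this to the paths $\pi^n$ from part $III$ of Lemma 3.1, and let $n=n(N)\to\infty$ slowly. We obtain laws of entropy at most $(I(\pi)+o(1))N$ under which $\iint e^{-x}\min\{1,|S^N-S|\}\to0$ in probability. By Lemma 6.1, $\pi^N$ is tight in $\D$ with continuous limits. The only possible limit is $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary 3.1]
The law of the trajectory has entropy $\Ent(\mu_N|\nu)=O(N)$ with respect to $\P_N$. The argument above, with $E=0$, shows that every limit is admissible, starts at $\pi_0$ and satisfies $\ell(\pi,\cdot)=0$. By (\ref{8.2}) there is only one such path.
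\end{proof}

\section{\bf Proof of Theorem 3.2.}

\begin{proof}
$I$. After conditioning on an event of probability tending to $1$, we may assume that the total mass of $\pi^N_0$ is bounded. For $f$ on the discrete torus put
$$
\|f\|_{-1}^2:=N^{-d}\sum_xf^\circ_x\,\big((-\Delta_N)^{-1}f^\circ\big)_x ,
$$
where $f^\circ$ is $f$ minus its mean, and $\Delta_N$ is $N^2$ times the lattice Laplacian. The effective resistance of an edge is $(1-N^{-d})/d$. So $\|e_y-e_x\|_{-1}^2\le N^{-d-2}/d$ for neighbours $x,y$.

Let $\Phi_\kappa$ be smooth, with $\Phi_\kappa'>0$ and $|\Phi_\kappa-\Phi|\le\kappa$ on $[0,\|\rho_0\|_\infty]$. Let $\zeta$ be the smooth solution of $\partial_t\zeta=\Delta\Phi_\kappa(\zeta)$ starting from a mollification $\zeta_0$ of $\rho_0$ with $\|\zeta_0-\rho_0\|_2^2\le\kappa$. The bounded weak solution $\rho$ exists and is unique \cite{Br}. By monotonicity of $\Phi$,
\begin{equation}\label{9.1}
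\|\zeta_t-\rho_t\|_{H^{-1}}^2\le C\kappa(1+t).
\end{equation}

Write $\zeta_x=\zeta(t,x/N)$ and $y_N(t):=\frac12\E\|\eta(t)-\zeta(t)\|^2_{-1}$. Each fixed Fourier mode of $\eta(0)$ converges. By the second moment bound, the modes above $M$ contribute at most $CM^{-2}$ to $y_N(0)$. Hence $\limsup y_N(0)\le C\kappa$.

The mean of $\eta-\zeta$ tends to $0$, by conservation of mass. Applying the generator, we therefore get
\begin{equation}\label{9.2}
\frac{dy_N}{dt}\le-\E N^{-d}\sum_xV(\eta_x,\zeta_x)+C\kappa+o(1)(1+y_N),
\end{equation}
where
$$
V(k,a):=g(k)(k-1-a)-\Phi(a)(k-a).
$$
We claim that
\begin{equation}\label{9.3}
\liminf_{N\to\infty}\int_0^t\E N^{-d}\sum_xV(\eta_x,\zeta_x)\,ds\ge0 .
\end{equation}

For bounded $a,a'$ we have $|V(k,a)-V(k,a')|\le C|a-a'|(1+k)$. So it suffices to treat a constant $a$ and the average over a macroscopic space-time box. Let $\xi$ be a limit in law of the configuration seen from a uniform point of the box. Then $\E\xi_0<\infty$.

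The initial entropy is $O(N^d)$, because $-\log\nu_{\varphi_0}(k)\le C(1+k)$. By the entropy production bound \cite[Section 5.2]{KL}, the averaged Dirichlet form of one bond is $O(N^{-2})$. So in every cube, the density of $\xi$ with respect to $\nu$ depends only on the number of particles. Thus $\xi$ is exchangeable, and by (\ref{6.2}), for bounded local $G$,
$$
\E[g(\xi_x)G(\xi-e_x)]=\E[g(\xi_y)G(\xi-e_y)].
$$
By de Finetti's theorem, the $\xi_x$ are i.i.d. given a random law $(f_k)$. Take $G={\bf 1}\{\xi_x=k\}G'$, where $G'$ depends only on sites other than $x$ and $y$. This gives $g(k+1)f_{k+1}=vf_k$ with $v:=\sum g(k)f_k$. So $f=\nu_v$, and by (\ref{1.1})
$$
\E[V(\xi_0,a)\,|\,f]=(v-\Phi(a))(R(v)-a)\ge0 .
$$
The negative part of $V(k,a)$ is $o(k)$, hence uniformly integrable. Fatou's lemma proves (\ref{9.3}).

Now (\ref{9.2}) gives $\limsup y_N(t)\le C\kappa(1+t)$. Combine this with (\ref{9.1}) and let $\kappa\to0$.

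\medskip
$II$. Put $m:=\int(\rho-\gamma)dx$. Choose $\sigma=\gamma\,dx+\sum_im_i\delta_{x_i}$, with finitely many atoms and $\sum m_i=m$, so that the constant path $\sigma$ lies in the interior of $O$. Condition the process on the event that $\eta_{\lfloor Nx_i\rfloor}(0)=\lfloor m_iN^d\rfloor$ for all $i$. By $[{\bf G}]$, this event has probability $\exp\{-N^d(\lambda_+m+o(1))\}$. It suffices to show that under the conditioned law $\pi^N$ converges to the constant path $\sigma$.

Clearly $\pi^N_0\to\sigma$. Since $g$ is bounded, Dynkin's formula shows that the paths are tight. Every limit is continuous and satisfies
$$
|\la\pi_t-\sigma,H\ra|\le g^*t\,\|\Delta H\|_1\quad\mbox{for smooth }H.
$$
Take $H(x)=b(\log|x-x_i|/\log\delta)$, where $b$ is smooth and non-decreasing, $b=0$ on $(-\infty,1]$ and $b=1$ on $[2,\infty)$. For $d\ge2$ we have $\|\Delta H\|_1\to0$ as $\delta\to0$. Hence $\pi_t(\{x_i\})=m_i$ for all $t$.

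On the other hand, $\P_N$ is stationary, and the conditioned law has density at most $\exp\{N^d(\lambda_+m+o(1))\}$. Chebyshev's inequality and formula (\ref{2.2}) on the torus therefore give $J(\pi_t)\le\lambda_+m$ a.s. for each $t$. The atoms at the points $x_i$ already account for all of this cost. So $\pi_t=\sigma$.
\end{proof}

\section{\bf Appendix.}

{\bf Lemma 10.1.} {\it Let $\Theta:=\sqrt\Phi$, $\v>0$ and $0<c<\gamma<C$. Suppose that $\bar S:\R\to\R$ has derivative $\bar\rho\in[c,C]$, with $\bar\rho-\gamma\in H^1(\R)$. Then there is a unique Lipschitz function $\tilde S$, with derivative $\tilde\rho\in[c,C]$, such that $\tilde p:=\Theta(\tilde\rho)$ satisfies
$$
\tilde p-\Theta(\gamma)\in H^1(\R),\qquad\tilde S-\v\,\partial_x\tilde p=\bar S .
$$
Moreover $\int\Lambda(\tilde\rho)\le\int\Lambda(\bar\rho)$, and $\|\partial_x\tilde p\|_\infty$ is bounded in terms of $\v$ and $C$. For two such data,
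\begin{equation}\label{10.1}
\int(\tilde S_1-\tilde S_2)_+\le\int(\bar S_1-\bar S_2)_+ .
\end{equation}}

\begin{proof}
The function $\Theta$ is Lipschitz on $[c,C]$. Continue it by constants outside this interval, and put $\Theta_\kappa(a):=\Theta(a)+\kappa a$ for $\kappa\in(0,1]$. The map
$$
V\mapsto V-\v\,\partial_x\Theta_\kappa(\bar\rho+\partial_xV)
$$
from $H^1$ to $H^{-1}$ is Lipschitz and strongly monotone, so it has a zero $V$. Put $\rho_\kappa:=\bar\rho+\partial_xV$ and $q:=\Theta_\kappa(\rho_\kappa)-\Theta_\kappa(\gamma)$. Then $q\in H^2$, $V=\v\,\partial_xq$, and
$$
\rho_\kappa-\v\,\partial_x^2q=\bar\rho .
$$

For $b>\gamma$, the set $\{\rho_\kappa>b\}$ is a bounded superlevel set of $q$. The integral of $\partial_x^2q$ over it is non-positive, so $\int(\rho_\kappa-b)_+\le\int(\bar\rho-b)_+$. In the same way, $\int(b-\rho_\kappa)_+\le\int(b-\bar\rho)_+$ for $b<\gamma$. Hence $c\le\rho_\kappa\le C$, and integration in $b$ gives
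$$
\int\Lambda(\rho_\kappa)\le\int\Lambda(\bar\rho),\qquad\|\rho_\kappa-\gamma\|_2\le\|\bar\rho-\gamma\|_2 .
$$
Thus $q$ is bounded in $H^2$ and in $W^{2,\infty}$, uniformly in $\kappa$. The second bound depends only on $\v$ and $C$.

Along a sequence $\kappa\to0$, the functions $\rho_\kappa$ converge weakly-$*$ to some $\tilde\rho$, and $\Theta(\rho_\kappa)$ converges locally uniformly to some $\tilde p$. The preimage of a closed interval under $\Theta$ is a closed interval, so $\tilde p=\Theta(\tilde\rho)$. The function $\tilde S:=\bar S+\v\,\partial_x\tilde p$ solves the problem. The inequality for $\Lambda$ passes to the limit by convexity.

It remains to prove (\ref{10.1}), which also gives uniqueness. Put $W:=\tilde S_1-\tilde S_2$ and $w:=\tilde p_1-\tilde p_2$. The function $w$ is continuous and vanishes at $\pm\infty$. Almost everywhere on $\{w\ne0\}$, the derivative $\partial_xW$ has the sign of $w$. So for every component $(\alpha,\beta)$ of $\{W>0\}$ we have $w(\alpha)\ge0\ge w(\beta)$, and
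$$
\int_\alpha^\beta W\le\int_\alpha^\beta(\bar S_1-\bar S_2)_++\v\,(w(\beta)-w(\alpha))\le\int_\alpha^\beta(\bar S_1-\bar S_2)_+ .
$$
Summing over the components proves (\ref{10.1}).
\end{proof}

\end{document}
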